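\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Sharp Multi-Frequency Oscillation Estimates]{Sharp Multi-Frequency Oscillation Estimates and Rearranged Trigonometric Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the worst-case $L^2(\R)$ norm of the $r$-variation of Bourgain's Fourier projections about $N$ frequencies is comparable to
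\[ \log N+\sqrt{\log \tfrac{r}{r-2}},\]
uniformly in $N$ and $r>2$. In particular, the optimal constant in Bourgain's maximal inequality has order $\log N$. For smooth cut-offs and fixed $r$, the $L^p(\R)$ norm has order exactly $N^{1/2-1/p}$ when $p>2$. When $1<p<2$, and at the weak-type endpoint $p=1$, it lies between $N^{1/p-1/2}\log N/\log\log N$ and $N^{1/p-1/2}\log N$. The last lower bound also shows that no sequence $o((\log n/\log\log n)^2)$ is a Weyl multiplier for all rearrangements of the trigonometric system.
\end{abstract}

\maketitle

\section{Introduction}
This paper asks how the oscillation of multi-frequency Fourier multipliers depends on the number of frequencies. We first fix the operators.

Let $\Theta\subset\R$ be a set of $N\geq 3$ frequencies, and put
\[ R_{k,\Theta}:=\Theta+(-2^{-k},2^{-k}),\qquad \Xi_kf:=(\one_{R_{k,\Theta}}\hat f)^{\vee},\qquad k\in\Z.\]
Bourgain's proof of the polynomial ergodic theorem \cite{B} rests on the following inequality.

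\begin{theorem}[Bourgain]\label{t:max}
For every such $\Theta$, $\|\sup_k|\Xi_kf|\|_{L^2(\R)}\lesssim \log^2N\,\|f\|_{L^2(\R)}$.
\end{theorem}

Bourgain, Kostyukovsky and Olevskii \cite{BKO} showed that a factor of at least $\log^{1/4}N$ is necessary. We will study a stronger quantity than the supremum.

\begin{definition}
The \emph{$r$-variation} of a sequence $(c_k)$ in a normed space is
\[ \V^r(c_k):=\sup_{k_0<\dots<k_m}\Big(\sum_{i=1}^m\|c_{k_i}-c_{k_{i-1}}\|^r\Big)^{1/r},\]
and $\V^\infty(c_k)$ is its diameter. For sequences of functions, $\V^r$ is taken pointwise unless a norm is specified.
\end{definition}

The single-frequency model is the dyadic martingale $\E_kg$, where $\E_k$ averages over dyadic intervals of length $2^k$. We need L\'epingle's inequality \cite{LE} with its optimal constant. Set
\[ \Lambda_r:=\Big(1+\log\frac{r}{r-2}\Big)^{1/2},\qquad 2<r\leq\infty,\]
reading $\frac{r}{r-2}$ as $1$ when $r=\infty$.

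\begin{proposition}[L\'epingle's Inequality, Sharp Form]\label{p:lep}
For every dyadic interval $Q$ and $2<r\leq\infty$,
\[ \|\V^r(\E_kg:2^k\leq|Q|)\|_{L^2(Q)}\lesssim\Lambda_r\|g\|_{L^2(Q)}.\]
\end{proposition}

Zorin-Kranich \cite{ZK2} obtained the constant $\sqrt{r/(r-2)}$. He observed that $\Lambda_r$ is a lower bound, and suggested on the basis of Taylor's theorem on Brownian paths \cite{T} that it might be attained.

Call $\Theta$ \emph{separated} if distinct elements are more than $1$ apart. For such $\Theta$, and a fixed $\varphi\in\mathcal C_c^\infty(-1/2,1/2)$ with $\varphi(0)=1$, define
\[ \widehat{\Phi_kf}(\beta):=\sum_{\theta\in\Theta}\varphi(2^k(\beta-\theta))\hat f(\beta),\qquad k\geq1.\]
Let $\mathbf V_p(N,r)$ be the supremum, over separated $\Theta$ of size $N$, of the norm of $f\mapsto\V^r(\Phi_kf:k\geq1)$ on $L^p(\R)$. When $p=1$ we use the norm from $L^1(\R)$ to $L^{1,\infty}(\R)$. Let $\mathbf V_\Xi(N,r)$ be the supremum, over \emph{all} $\Theta$ of size $N$, of the norm of $f\mapsto\V^r(\Xi_kf:k\in\Z)$ on $L^2(\R)$. Our main result determines both $L^2$ quantities.

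\begin{theorem}\label{t:L2}
Uniformly in $N\geq3$ and $2<r\leq\infty$,
\[ \mathbf V_\Xi(N,r)\approx\mathbf V_2(N,r)\approx\log N+\Lambda_r.\]
In particular, the optimal constant in Theorem \ref{t:max} is comparable to $\log N$.
\end{theorem}

Away from $L^2$, the natural guess is $N^{|1/p-1/2|}$ with no further loss. This is true above $L^2$ and false below it.

\begin{theorem}\label{t:Lp}
Let $2<r\leq\infty$. If $2<p<\infty$, then
\begin{equation}\label{e:high}
N^{1/2-1/p}\lesssim_p\mathbf V_p(N,r)\lesssim_p\Big(\frac{r}{r-2}\Big)^2N^{1/2-1/p}.
\end{equation}
If $1\leq p<2$, then
\begin{equation}\label{e:low}
N^{1/p-1/2}\frac{\log N}{\log\log N}\lesssim_p\mathbf V_p(N,r)\lesssim_pN^{1/p-1/2}(\log N+\Lambda_r).
\end{equation}
\end{theorem}

We have not closed the gap of $\log\log N$ in \eqref{e:low}. Remark \ref{r:PV} shows that replacing $\log N$ by $o(\log N)$ in the upper bound would improve the P\'olya--Vinogradov inequality.

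The closest earlier work is that of Krause \cite{K}, which follows \cite{D,NOT,ZK1}. The bounds there are $(\frac{r}{r-2})^2\log^2N$ on $L^2$, $C_{\epsilon,p}(\frac{r}{r-2})^2N^{|1/p-1/2|+\epsilon}$ on $L^p$, and $C(\frac{r}{r-2})^4N^{1/2}\log^4N+C_\epsilon N^{1/2+\epsilon}$ at the endpoint. For separated frequencies, Guo and Zorin-Kranich \cite{GZK} convert a single-frequency bound $(r-2)^{-\eta}$ into the $L^2$ bound $(\frac{r}{r-2}\log N)^{1+\eta}$; by \cite{ZK2}, one may take $\eta=1/2$. These $L^2$ arguments use metric entropy, which \emph{multiplies} the costs of $N$ and $r$.

Our $L^2$ argument instead divides the scales into $O(N\log N)$ blocks, on each of which there is no loss in $N$ at all. It extends to arbitrary frequencies the idea of averaging over a common period, used for rational frequencies by Lacey \cite{L}. The lower bound $\log N$ is not a new construction: it combines the transference idea of \cite{BKO} with a theorem of Karagulyan \cite{Kar}.

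The lower bound in \eqref{e:low} does require a new example. For a permutation $\sigma$ of $\{1,\dots,N\}$, let
\[ G_\sigma(x):=\max_{i\leq N}\Big|\sum_{j\leq i}e(\sigma(j)x)\Big|,\qquad \mathcal W_N:=\max_\sigma\|G_\sigma\|_{L^{1/2}(\T)}.\]
The Menshov--Rademacher inequality gives $\mathcal W_N\lesssim N^{1/2}\log N$, and we show that this is nearly attained.

\begin{theorem}\label{t:flat}
For $N\geq3$, we have $\mathcal W_N\gtrsim N^{1/2}\log N/\log\log N$.
\end{theorem}

\begin{corollary}\label{c:weyl}
Let $w(n)=o((\log n/\log\log n)^2)$ be positive and nondecreasing. There are an enumeration $n_1,n_2,\dots$ of $\Z$ and coefficients with $\sum_j|a_j|^2w(j)<\infty$ such that $\sum_ja_je(n_jx)$ diverges almost everywhere.
\end{corollary}

Ul'yanov asked in 1964 for the exact threshold in this statement; see \cite{Kar,Kar2}. By the Menshov--Rademacher theorem, the statement fails for $w(n)=\log^2n$. The best earlier result known to us is Karagulyan's \cite{Kar}, which covers $w(n)=o(\log n)$.

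\section{Preliminaries}
\subsection{Notation}
We write $e(t):=e^{2\pi it}$, $\T:=\R/\Z$, and $\|t\|_\T$ for the distance from $t$ to $\Z$. Vectors $v\in\mathbb C^\Theta$ carry the Euclidean norm $|v|$, and
\[ \ee(x)\cdot v:=\sum_{\theta\in\Theta}e(\theta x)v_\theta.\]
Fix a smooth $\rho$ with $\one_{[-1/4,1/4]}\leq\rho\leq\one_{[-1/2,1/2]}$, and put
\[ \phi_k:=\varphi(2^k\cdot)^\vee,\qquad \widehat{f_\theta}(\beta):=\rho(\beta)\hat f(\beta+\theta),\qquad \vec f:=(f_\theta)_{\theta\in\Theta}.\]
Then $\Phi_kf=\ee\cdot(\phi_k*\vec f)$ for $k\geq1$. If $\Theta$ is separated, Plancherel's theorem gives $\|\vec f\|_2\leq\|f\|_2$.

By monotone convergence, we may restrict $k$ to a finite interval when proving upper bounds. Since $\V^r$ decreases in $r$, we may also take $r<\infty$. The proofs of the upper bounds use only that $|\Theta|\leq N$.

\subsection{Asymptotic Notation}
The notation $X\lesssim Y$ means $X\leq CY$, where $C$ depends at most on $\varphi$ and on any parameters shown as subscripts. We write $X\approx Y$ when $X\lesssim Y\lesssim X$.

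\subsection{Elementary Oscillation Inequalities}
For $r\geq2$ we have $\V^r(c_k)\leq2(\sum_k|c_k|^2)^{1/2}$. Every integer interval is a disjoint union of dyadic intervals, at most two of each length. Hence, as in \cite{LL1},
\begin{equation}\label{e:RM}
\V^r(c_j:0\leq j\leq2^m)\leq2\sum_{n=0}^m\Big(\sum_{0\leq i<2^{m-n}}|c_{(i+1)2^n}-c_{i2^n}|^r\Big)^{1/r}.
\end{equation}
If the indices are partitioned into intervals $J=[a_J,b_J]$, then for $r\geq2$ (see \cite{JSW})
\begin{equation}\label{e:split}
\V^r(c_k)\lesssim\V^2(c_{b_J}:J)+\Big(\sum_J\V^r(c_k:k\in J)^2\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{l:glue}
Let $(P_k)_{k\in K}$ be orthogonal projections with decreasing ranges on a Hilbert space $\mathcal H$, and let $T:\mathcal H\to L^2(\R)$ be linear with norm $O(1)$. Suppose that $K\subset\Z$ is a disjoint union of $m$ finite intervals $J$, and that $\|\V^r(TP_kF:k\in J)\|_2\leq A\|F\|$ for every $J$ and $F$. Then
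\[ \|\V^r(TP_kF:k\in K)\|_2\lesssim(A+\log2m)\|F\|.\]
\end{lemma}
\begin{proof}
Apply \eqref{e:split}. The variation over $J$ is unchanged when $F$ is replaced by $(P_{a_J}-P_{b_J})F$. These vectors are mutually orthogonal, so the second term of \eqref{e:split} has norm at most $A\|F\|$. For the first term use \eqref{e:RM} with $r=2$. It has $O(\log 2m)$ summands, and by orthogonality each has norm $O(\|F\|)$.
\end{proof}

We will use two standard single-frequency estimates. The first is the square function bound from \cite[\S3]{JSW},
\begin{equation}\label{e:JSW}
\sum_k\|\phi_k*g-\E_kg\|_2^2\lesssim\|g\|_2^2.
\end{equation}
The second is the vector-valued variational inequality of \cite{KZK}, in the form recorded in \cite[\S2.1]{K}: for $\mathbb C^\Theta$-valued $\vec F$,
\begin{equation}\label{e:KZK}
\|\V^s(\phi_k*\vec F)\|_p\lesssim_p\frac{s}{s-2}\|\vec F\|_p,\qquad s>2,\quad 1<p<\infty.
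\end{equation}

Finally, let $\Theta$ be separated and let $I$ be an interval. Majorizing $\one_I$ by a function with Fourier support in $[-1,1]$ gives the large sieve inequality
\begin{equation}\label{e:sieve}
\int_I|\ee(x)\cdot v|^2\,dx\lesssim|I|\,|v|^2,\qquad |I|\geq1.
\end{equation}
Since $|\ee(x)\cdot v|\leq N^{1/2}|v|$, it follows that $\|\ee\cdot v\|_{L^p(I)}\lesssim N^{1/2-1/p}|v|$ when $|I|=1$ and $p\geq2$. For such $I$, a smooth function $\vec G$, and $x\in I$,
\[ |\ee(x)\cdot\vec G(x)|\leq\int_I|\ee(x)\cdot\vec G(t)|+|\ee(x)\cdot\vec G'(t)|\,dt.\]
Minkowski's inequality therefore gives
\begin{equation}\label{e:local}
\|\ee\cdot\vec G\|_{L^p(I)}\lesssim N^{1/2-1/p}\int_I|\vec G|+|\vec G'|,\qquad |I|=1,\quad p\geq2.
\end{equation}

\section{The Upper Bound in Theorem \ref{t:L2}}
We will prove the following vector-valued estimate, which also drives the endpoint argument.

\begin{proposition}\label{p:vec}
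If $\Theta$ is separated and $\vec F\in L^2(\R;\mathbb C^\Theta)$, then
\[ \|\V^r(\ee\cdot(\phi_k*\vec F):k\geq1)\|_2\lesssim(\log N+\Lambda_r)\|\vec F\|_2.\]
\end{proposition}

Taking $\vec F=\vec f$ bounds $\mathbf V_2(N,r)$. We first dispose of the rough cut-offs, along the lines of \cite{B,K}.

\begin{proof}[Reduction to Smooth Cut-Offs]
Suppose first that $\Theta$ is separated. Let $\beta$ be at distance $\delta$ from $\Theta$. The symbols of $\Xi_k$ and $\Phi_k$ differ at $\beta$ by $O(2^k\delta)$ if $2^k\delta<1$, and both vanish otherwise. Hence
\begin{equation}\label{e:rough}
\sum_{k\geq1}\|\Xi_kf-\Phi_kf\|_2^2\lesssim\|f\|_2^2,
\end{equation}
and Proposition \ref{p:vec} gives the desired bound for $\V^r(\Xi_kf:k\geq1)$.

Now let $\Theta$ be arbitrary. Call $k$ exceptional if $1/(4N)\leq2^kg\leq4$ for some gap $g$ between consecutive points of $\Theta$. There are $O(N\log N)$ such $k$. Partition the scales into exceptional singletons and maximal intervals $J=[a,b]$ of non-exceptional scales.

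For such a $J$, each gap is either greater than $2^{2-a}$ or less than $2^{-b}/(4N)$. Thus $\Theta$ splits into clusters of diameter less than $2^{-b}/4$, which are more than $2^{2-a}$ apart. Let $\Theta'$ contain one point from each cluster. For $k\in J$,
\[ R_{k,\Theta}\setminus R_{k,\Theta'}\subset\{\beta:2^{-k}\leq\operatorname{dist}(\beta,\Theta')<2^{1-k}\}.\]
These sets are disjoint, so replacing $\Theta$ by $\Theta'$ on $J$ costs $O(\|f\|_2)$. Dilating the frequencies by $2^{a-1}$ makes $\Theta'$ separated and moves $J$ into $\{k\geq1\}$. So the bound $O(\log N+\Lambda_r)$ holds on each $J$. Lemma \ref{l:glue}, with $P_k=\Xi_k$ and $T$ the identity, completes the reduction.
\end{proof}

The heart of the matter is the next lemma.

\begin{lemma}\label{l:blocks}
Let $\Theta$ be separated. Any finite interval of scales $k\geq1$ can be partitioned into $O(N\log N)$ intervals $J$ such that, for all $\vec F$ and $r>2$,
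\[ \|\V^r(\ee\cdot\E_k\vec F:k\in J)\|_2\lesssim\Lambda_r\|\vec F\|_2.\]
\end{lemma}
\begin{proof}
We measure the density of almost-periods of $\ee$ at each scale. Put
\[ \psi(t):=\prod_{\theta\in\Theta}(1-N\|\theta t\|_\T)_+,\qquad \kappa_k(t):=2^{-k}(1-2^{-k}|t|)_+,\qquad d_k:=\int\psi\kappa_k.\]
The function $(1-N\|z\|_\T)_+$ has nonnegative Fourier coefficients that sum to $1$, and its mean is $1/N$. So $\psi(t)=\int e(\beta t)\,d\nu(\beta)$ for a probability measure $\nu$ with $\nu(\{0\})\geq N^{-N}$. Therefore
\[ d_k=\int\Big(\frac{\sin\pi2^k\beta}{\pi2^k\beta}\Big)^2d\nu(\beta)\in[N^{-N},1].\]
Since $|\sin2t|\leq2|\sin t|$, the sequence $d_k$ is nonincreasing.

Because $\widehat{\kappa_k}\geq0$ and $\nu\geq0$, we also have $\psi*\kappa_k\leq d_k$ everywhere. As $\kappa_k\geq2^{-k-1}$ on $[-2^{k-1},2^{k-1}]$, this gives
\begin{equation}\label{e:pd}
\frac1{|I|}\int_I\psi(u-x)\,dx\leq2d_k\qquad\text{for all }u\in\R\text{ and all intervals with }|I|=2^k.
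\end{equation}
Partition the scales according to the value of $\lfloor\log_2d_k\rfloor$. This produces $O(N\log N)$ intervals, and on each one, $J=[a,b]$, we have $d_a\leq2d_b$.

Fix such a $J$, and decouple the oscillating factor from the martingale by setting
\[ W(x,u):=\V^r(\ee(u)\cdot\E_k\vec F(x):k\in J),\qquad U(x)^2:=\sum_\theta\V^r(\E_kF_\theta(x):k\in J)^2.\]
We must bound $W(x,x)$. If $\psi(u-x)>0$, then $|e(\theta u)-e(\theta x)|\leq2\pi/N$ for every $\theta$, and so
\[ W(x,x)\leq W(x,u)+2\pi U(x).\]
Let $Q$ be a dyadic interval of length $2^b$, and let $x\in Q$. Square the last inequality and average it in $u$ against the probability density $\psi(u-x)\kappa_b(u-x)/d_b$. This density is at most $\psi(u-x)\one_{3Q}(u)/(d_b|Q|)$. Integrating in $x$, we get
\[ \int_QW(x,x)^2\,dx\lesssim\frac1{d_b|Q|}\int_{3Q}\int_Q\psi(u-x)W(x,u)^2\,dx\,du+\int_QU^2.\]
For fixed $u$, the function $W(\cdot,u)$ is constant on dyadic intervals of length $2^a$. By \eqref{e:pd}, we may thus replace $\psi(u-x)$ by $2d_a\leq4d_b$.

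Now apply Proposition \ref{p:lep} to the scalar function $\ee(u)\cdot\vec F$, for each fixed $u$, and to each $F_\theta$. This gives
\[ \int_QW(x,x)^2\,dx\lesssim\Lambda_r^2\int_Q\frac1{|Q|}\int_{3Q}|\ee(u)\cdot\vec F(x)|^2\,du\,dx+\Lambda_r^2\int_Q|\vec F|^2.\]
By \eqref{e:sieve}, the right side is $O(\Lambda_r^2\int_Q|\vec F|^2)$. Sum over $Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:vec}]
On each dyadic interval of length $1$, the function $\phi_k*\vec F-\E_k\vec F$ is smooth, with derivative $\phi_k'*\vec F$. Also $\|\phi_k'*\vec F\|_2\lesssim2^{-k}\|\vec F\|_2$. So \eqref{e:local} with $p=2$ and \eqref{e:JSW} give
\[ \sum_{k\geq1}\|\ee\cdot(\phi_k*\vec F-\E_k\vec F)\|_2^2\lesssim\|\vec F\|_2^2.\]
It therefore suffices to estimate $\V^r(\ee\cdot\E_k\vec F:k\geq1)$, and we may assume that $\vec F=\E_0\vec F$. On the range of $\E_0$, the map $T\vec F:=\ee\cdot\vec F$ has norm $O(1)$ by \eqref{e:sieve}. Lemmas \ref{l:blocks} and \ref{l:glue}, with $P_k=\E_k$, finish the proof.
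\end{proof}

It remains to supply the single-frequency input.

\begin{proof}[Proof of Proposition \ref{p:lep}]
We may assume that $2<r\leq3$, that $g$ is real with mean zero on $Q$, and that there are finitely many scales. By Skorokhod embedding, the martingale has the law of Brownian motion $B$ sampled at increasing stopping times. The last of these, $\tau$, satisfies $\E\tau\leq|Q|^{-1}\int_Qg^2$. (For a dyadic martingale one simply uses successive exit times from symmetric intervals.) So it suffices to show that
\begin{equation}\label{e:BM}
\E\,\V^r(B_t:0\leq t\leq\tau)^2\lesssim\Lambda_r^2\,\E\tau.
\end{equation}

First consider $Y:=\V^r(B_t:0\leq t\leq1)$; compare \cite{T}. Let $\Omega$ be the oscillation of $B$ on $[0,1]$, which has a Gaussian tail. For $n\geq0$ and $0\leq i<2^n$, let $\Omega_{n,i}$ be the oscillation on $I_{n,i}:=[i2^{-n},(i+2)2^{-n}]$. It has the law of $2^{(1-n)/2}\Omega$.

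Fix $A\geq1$ and a partition of $[0,1]$. The increments with $|B_t-B_s|\leq A\sqrt{t-s}$ contribute at most $A^r$ to the sum of $r$th powers. Any other increment with $2^{-n-1}<t-s\leq2^{-n}$ lies in some $I_{n,i}$ with $\Omega_{n,i}>A2^{-(n+1)/2}$, and each $I_{n,i}$ contains at most four of these. Hence
\[ \E Y^r\leq A^r+4\sum_{n\geq0}2^n2^{(1-n)r/2}\,\E\big[\Omega^r\one_{\Omega>A/2}\big]\leq A^r+\frac{C}{r-2}e^{-cA^2}.\]
Taking $A$ to be a large multiple of $\Lambda_r$ gives $\E Y^2\lesssim\Lambda_r^2$.

Now let $Y_j:=\V^r(B_t:2^j\leq t\leq2^{j+1})$ for $j\in\Z$. It has the law of $2^{j/2}Y$ and is independent of the path up to time $2^j$. We have
\[ \V^r(B_t:0\leq t\leq\tau)\leq\sum_j(Y_j-\E Y_j)\one_{\tau>2^j}+\sum_j(\E Y_j)\one_{\tau>2^j}.\]
The first sum has orthogonal terms, so its second moment is $\lesssim\Lambda_r^2\sum_j2^j\mathbb P(\tau>2^j)\lesssim\Lambda_r^2\E\tau$. The second sum is $O(\Lambda_r\tau^{1/2})$. This proves \eqref{e:BM}.
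\end{proof}

\section{The Upper Bounds in Theorem \ref{t:Lp}}
Throughout this section $\Theta$ is separated.

\subsection{High Exponents}
Above $L^2$, chaining converges geometrically and no logarithm appears. We use the following form of Kolmogorov's argument; compare \cite[Lemma 3.2]{NOT}.

\begin{lemma}\label{l:chain}
Let $1\leq s<r\leq p<\infty$, and let $(h_k)$ be a finite sequence in $L^p(I)$. Denote by $V$ its $s$-variation in the norm of $L^p(I)$. Then
\[ \|\V^r(h_k)\|_{L^p(I)}\lesssim(1/s-1/r)^{-1}V.\]
\end{lemma}
\begin{proof}
Normalize $V=1$, and let $t_k\in[0,1]$ be the $s$th power of the $s$-variation of $(h_l)_{l\leq k}$ in $L^p(I)$. Then $\|h_k-h_l\|_p^s\leq t_k-t_l$ for $l\leq k$. The piecewise linear curve $H:[0,1]\to L^p(I)$ with $H(t_k)=h_k$ therefore satisfies $\|H(t)-H(t')\|_p\leq3|t-t'|^{1/s}$. By continuity, \eqref{e:RM}, and Minkowski's inequality, which applies since $p\geq r$,
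\[ \|\V^r(h_k)\|_p\leq2\sum_{n\geq0}\Big(\sum_{0\leq i<2^n}\|H((i+1)2^{-n})-H(i2^{-n})\|_p^r\Big)^{1/r}\leq6\sum_{n\geq0}2^{n/r-n/s}.\qedhere\]
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{e:high}]
We may assume that $r\leq p$. Put $s:=(r+2)/2$. On a unit interval $I$, apply \eqref{e:local} to $\vec G=(\phi_k-\phi_l)*\vec f$. Lemma \ref{l:chain} and Minkowski's inequality then give
\[ \|\V^r(\Phi_kf)\|_{L^p(I)}\lesssim_p\frac{r}{r-2}N^{1/2-1/p}\int_I\V^s(\phi_k*\vec f\,)+\V^s(\phi_k*\vec f\,').\]
Sum the $p$th powers over a partition of $\R$ into unit intervals, and use \eqref{e:KZK}.

It remains to check that $\|\vec f\|_p+\|\vec f\,'\|_p\lesssim\|f\|_p$. We have $f_\theta(x)=\int\rho^\vee(x-y)f(y)e(-\theta y)\,dy$. The dual form of \eqref{e:sieve}, applied on each interval of the partition, yields
\[ |\vec f(x)|+|\vec f\,'(x)|\lesssim\sum_I(1+\operatorname{dist}(x,I))^{-2}\|f\|_{L^2(I)}.\]
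Since $\|f\|_{L^2(I)}\leq\|f\|_{L^p(I)}$, Young's inequality gives the claim.
\end{proof}

\subsection{The Endpoint and Low Exponents}
Earlier endpoint estimates \cite{NOT,K} use a multi-frequency Calder\'on--Zygmund decomposition of $f$. We apply the classical decomposition to $\vec f$ instead.

\begin{proof}[Proof of the upper bound in \eqref{e:low}]
Put $A:=\log N+\Lambda_r$ and
\[ \mathcal T\vec F:=\V^r(\ee\cdot(\phi_k*\vec F):k\geq1).\]
We claim that $\|\mathcal T\vec F\|_{1,\infty}\lesssim A\|\vec F\|_1$. Since $\|\vec f\|_1\lesssim N^{1/2}\|f\|_1$, this gives the case $p=1$. Marcinkiewicz interpolation with the $L^2$ bound then gives $1<p<2$.

Decompose $\vec F=\vec g+\sum_Q\vec b_Q$ at height $\lambda/A$. Each $\vec b_Q$ has mean zero and is supported in the interval $Q$, and
\[ \|\vec g\|_2^2\lesssim\frac\lambda A\|\vec F\|_1,\qquad\sum_Q|Q|\lesssim\frac A\lambda\|\vec F\|_1,\qquad\sum_Q\|\vec b_Q\|_1\lesssim\|\vec F\|_1.\]
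By Proposition \ref{p:vec}, the sets $\{\mathcal T\vec g>\lambda/2\}$ and $\bigcup3Q$ both have measure $O(A\|\vec F\|_1/\lambda)$. So it suffices to show that
\begin{equation}\label{e:bad}
\sum_{k\geq1}\int_{\R\setminus3Q}|\ee(x)\cdot(\phi_k*\vec b_Q)(x)|\,dx\lesssim\|\vec b_Q\|_1.
\end{equation}
Let $c$ be the center of $Q$. For $y\in Q$ and $x\notin3Q$,
\[ |\phi_k(x-y)-\phi_k(x-c)|\lesssim\min\Big\{\frac{|Q|}{2^k},\frac{2^k}{|Q|}\Big\}\,\omega_k(x),\qquad\omega_k(x):=\frac{2^{-k}}{(1+2^{-k}|x-c|)^{2}}.\]
The weight $\omega_k$ has integral $O(1)$. Since $k\geq1$, it varies by a bounded factor on each unit interval. So \eqref{e:sieve} gives $\int\omega_k(x)|\ee(x)\cdot v|\,dx\lesssim|v|$.

As $\vec b_Q$ has mean zero, the left side of \eqref{e:bad} is at most
\[ \int_Q\sum_{k\geq1}\int_{\R\setminus3Q}|\phi_k(x-y)-\phi_k(x-c)|\,|\ee(x)\cdot\vec b_Q(y)|\,dx\,dy\lesssim\int_Q|\vec b_Q(y)|\,dy.\qedhere\]
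\end{proof}

\section{Rearranged Trigonometric Series and the Lower Bounds}
\subsection{The Proof of Theorem \ref{t:flat}}
Our example lives on $\Z_q^2$, where $\Z_q:=\Z/q\Z$ carries its uniform probability measure. We first transfer such examples to the circle.

\begin{lemma}\label{l:finite}
Let $q^2\leq N$. Order the characters of $\Z_q^2$ arbitrarily, and give them coefficients of modulus at most $1$. If $\mathcal D$ is the maximum modulus of the resulting partial sums, then $\|\mathcal D\|_{L^{1/2}(\Z_q^2)}\lesssim\mathcal W_N$.
\end{lemma}
\begin{proof}
We use repeatedly that $g\mapsto\int|g|^{1/2}$ is subadditive. Consider first a sum $\sum_{0\leq n<N}c_ne(nx)$ with $|c_n|\leq1$, taken in any order. We claim that its maximal partial sum has $L^{1/2}(\T)$ quasi-norm $O(\mathcal W_N)$. If $c_n\in\{0,1\}$, this follows by moving the terms with $c_n=0$ to the end. In general, binary expansion gives $c=\sum_{j=0}^3\sum_{k\geq1}i^j2^{-k}\one_{A_{j,k}}$ for suitable sets $A_{j,k}$, and the claim follows.

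Now write $n=\xi+q\eta$ and $x=a/q+(b+u)/q^2$, with integers $0\leq\xi,\eta,a,b<q$ and with $u\in[0,1)$. Then
\[ e\Big(\frac{\xi a+\eta b}{q}\Big)=e(nx)\,e\Big(-\frac\xi q\cdot\frac bq\Big)\,e\Big(-\frac n{q^2}\cdot u\Big).\]
Expanding the last two factors in power series gives
\[ \mathcal D(a,b)\leq\sum_{j,k\geq0}\frac{(2\pi)^{j+k}}{j!\,k!}\mathcal D_{j,k}(x).\]
Here $\mathcal D_{j,k}$ is the maximal partial sum on $\T$ whose coefficients are the original ones multiplied by $(\xi/q)^j(n/q^2)^k\in[0,1]$. Take square roots, integrate in $x$, and apply the claim.
\end{proof}

The construction groups frequencies along lines through the origin and orders the lines lexicographically. It is related to Karagulyan's ordering by sectors \cite{Kar} and to Lewko's Walsh example \cite{Lew}; the building block is a function constant on lines, as in Dillon's partial spread construction \cite{Dil}. The examples in \cite{Kar,Lew} spread their mass over many magnitudes, which loses a factor of $\sqrt{\log N}$ in measure. In ours, all nonzero coefficients have the same modulus.

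\begin{proof}[Proof of Theorem \ref{t:flat}]
Since $G_\sigma\geq1$, we may assume that $N$ is large. Let $L$ be the largest integer with $4L^{4L}\leq N$, so that $L\approx\log N/\log\log N$. Choose distinct primes $q_1,\dots,q_{L-1}$ in $(100L,L^2)$. By Bertrand's postulate, there is a prime $q_L>L^2$ such that $q:=q_1\cdots q_L$ lies in $[N^{1/2}/2,N^{1/2}]$. Note that $\prod_l(1-1/q_l)\geq0.99$.

Identify $\Z_q^2$ with $\prod_l\Z_{q_l}^2$, with coordinates $(x_l,y_l)$, and put $\omega_l:=e(1/q_l)$. For $s=(s_1,\dots,s_L)$ with $0\leq s_l<q_l$, define
\[ D_s(x,y):=\prod_{l=1}^L\Big(\omega_l^{s_l}\sum_{\xi=1}^{q_l-1}\omega_l^{\xi(x_l+s_ly_l)}\Big).\]
The $l$th component of any frequency of $D_s$ has the form $(\xi,s_l\xi)$ with $\xi\neq0$, and this determines $s_l$. So the $D_s$ have disjoint spectra, and their nonzero coefficients are unimodular. Order the characters so that the spectra of the $D_s$ appear consecutively, in the lexicographic order $\prec$. Give all remaining characters the coefficient zero.

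Condition on the event that every $y_l$ is nonzero, which has probability at least $0.99$. Define $0\leq t_l<q_l$ by $x_l+t_ly_l\equiv0\pmod{q_l}$. Then each $t_l$ is uniformly distributed, and the $l$th factor of $D_s$ equals $\omega_l^{s_l}(q_l\one_{s_l=t_l}-1)$. After division by $q_l\omega_l^{t_l}$, this factor has the following three properties:
\begin{itemize}
\item its sum over all $s_l$ is $1$;
\item its value at $s_l=t_l$ is $1-1/q_l$;
\item its sum over $s_l<t_l$ is $\gamma_l(1-\omega_l^{-t_l})$, where $\gamma_l:=\dfrac1{q_l(1-\omega_l)}$.
\end{itemize}
Sort the $s\prec t$ by the first coordinate in which they differ from $t$. This gives the exact formula
\[ \sum_{s\prec t}D_s(x,y)=q\Big(\prod_l\omega_l^{t_l}\Big)Z,\qquad Z:=\sum_{l=1}^L\gamma_l(1-\omega_l^{-t_l})\prod_{j<l}\Big(1-\frac1{q_j}\Big).\]
The left side is one of our partial sums, so $\mathcal D\geq q|Z|$.

Since $q_l>100$, we have
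\[ |\gamma_l|=\frac1{2q_l\sin(\pi/q_l)}\leq\frac16,\qquad\operatorname{Im}\gamma_l=\frac{\cot(\pi/q_l)}{2q_l}\geq0.15.\]
Each $\omega_l^{-t_l}$ has mean zero. Hence $|Z|\leq L/3$ and $\E|Z|\geq\operatorname{Im}\E Z\geq L/7$, which together give $\E|Z|^{1/2}\gtrsim L^{1/2}$. Thus $\|\mathcal D\|_{L^{1/2}}\gtrsim qL$, and Lemma \ref{l:finite} completes the proof.
\end{proof}

\subsection{The Lower Bounds in Theorems \ref{t:L2} and \ref{t:Lp}}
For a permutation $\sigma$ of $\{1,\dots,N\}$ and a trigonometric polynomial $h$, let
\[ S_\sigma^*h(x):=\max_{i\leq N}\Big|\sum_{j\leq i}\hat h(\sigma(j))e(\sigma(j)x)\Big|.\]
The following is a version of the transference argument in \cite{BKO}.

\begin{lemma}\label{l:transfer}
For $1<p<\infty$, we have $\|S_\sigma^*h\|_{L^p(\T)}\lesssim\mathbf V_p(N,\infty)\|h\|_{L^p(\T)}$. The same holds for $p=1$ with $L^{1,\infty}(\T)$ on the left.
\end{lemma}
\begin{proof}
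For a large integer $A$, let
\[ \theta_j:=\tfrac32\sigma(j)+2^{-A(2N-2j+3)}\quad(1\leq j\leq N),\qquad k_i:=A(2N-2i+2)\quad(0\leq i\leq N).\]
The $\theta_j$ are separated. Let $m_i$ be the symbol of $\Phi_{k_i}$. Then $m_i(\frac32\sigma(j))=\varphi(-2^{A(2j-2i-1)})$, which is $1+O(2^{-A})$ for $j\leq i$ and $0$ for $j>i$. Also, $m_i$ vanishes at the other points of $\frac32\Z$.

Fix a Schwartz function $\zeta$ with compact Fourier support and with $|\zeta|\geq1$ on $[0,1]$. Put $f_R(x):=h(3x/2)\zeta(x/R)$, so that $\|f_R\|_p\lesssim R^{1/p}\|h\|_{L^p(\T)}$. Since $m_i$ is smooth, as $R\to\infty$ we have
\[ \Phi_{k_i}f_R(x)=\zeta(x/R)\sum_nm_i(3n/2)\hat h(n)e(3nx/2)\]
up to an error whose $L^p$ norm is $o(R^{1/p})$. For $i=0$ the sum vanishes. So on $[0,R]$ we have $\V^\infty(\Phi_kf_R)(x)\geq S_\sigma^*h(3x/2)-O_h(2^{-A})$, up to an error of the same kind. Let $R\to\infty$, and then let $A\to\infty$.
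\end{proof}

Since $\V^r\geq\V^\infty$, a lower bound for $r=\infty$ holds for every $r$.

\medskip\noindent\emph{The case $1\leq p<2$.}
Let $h$ be a de la Vall\'ee Poussin kernel with $\hat h=1$ on $[1,N]$ and $\|h\|_p\lesssim N^{1-1/p}$. Then $S_\sigma^*h=G_\sigma$. On a probability space $\|g\|_{1/2}\leq4\|g\|_{1,\infty}\leq4\|g\|_p$, so Lemma \ref{l:transfer} gives
\begin{equation}\label{e:WV}
\mathcal W_N\lesssim N^{1-1/p}\,\mathbf V_p(N,\infty).
\end{equation}
Theorem \ref{t:flat} now yields the lower bound in \eqref{e:low}.

\medskip\noindent\emph{The case $p>2$.}
By Khintchine's inequality, there is $h=\sum_{n=1}^N\pm e(nx)$ with $\|h\|_p\lesssim_pN^{1/2}$. Replacing $h$ by $-h$ if necessary, we may assume that at least half of the signs are positive. Let $\sigma$ list those frequencies first. Then $S_\sigma^*h\geq N/4$ when $|x|\leq1/(10N)$, so $\|S_\sigma^*h\|_p\gtrsim N^{1-1/p}$. Lemma \ref{l:transfer} gives the lower bound in \eqref{e:high}.

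\medskip\noindent\emph{The case $p=2$.}
Karagulyan \cite[Theorem 1.1]{Kar} proved that for each $N>1$ there is a $\sigma$ for which $S_\sigma^*$ has norm $\gtrsim\log N$ on $L^2(\T)$. So $\mathbf V_2(N,r)\gtrsim\log N$.

For the dependence on $r$ we follow the remark in \cite{ZK2}. If $S_k$ is a simple random walk, then $\V^2(S_k:0\leq k\leq n)^2\sim2n\log\log n$ almost surely \cite{LL2}; see also \cite{Q}. For $r$ near $2$, take $n:=\lfloor\exp(1/(r-2))\rfloor$. On sequences with $n$ increments, H\"older's inequality gives $\V^2\leq n^{1/2-1/r}\V^r\leq2\V^r$.

Let $g$ be the sum of the first $n$ Rademacher functions on $[0,2^{n+1})$. Then $\|\V^r(\E_kg:k\geq1)\|_2\gtrsim\Lambda_r\|g\|_2$. For any separated $\Theta$ and any $\theta\in\Theta$, the function $f:=e(\theta\,\cdot)(\rho^\vee*g)$ satisfies $\|f\|_2\leq\|g\|_2$ and $\Phi_kf=e(\theta\,\cdot)(\phi_k*g)$. By \eqref{e:JSW}, $\mathbf V_2(N,r)\geq c\Lambda_r-C$. Together with the previous bound, this gives $\mathbf V_2(N,r)\gtrsim\log N+\Lambda_r$.

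Finally, $\mathbf V_\Xi\geq\mathbf V_2-C$ by \eqref{e:rough}. Also $\mathbf V_\Xi\geq1$, since $\Xi_kf\to f$ as $k\to-\infty$ and $\Xi_kf\to0$ as $k\to\infty$. Hence $\mathbf V_\Xi\gtrsim\mathbf V_2$. The assertion about Theorem \ref{t:max} follows from
\[ \tfrac12\V^\infty(\Xi_kf)\leq\sup_k|\Xi_kf|\leq|\Xi_0f|+\V^\infty(\Xi_kf).\]
This completes the proofs of Theorems \ref{t:L2} and \ref{t:Lp}.

\begin{remark}\label{r:PV}
Let $\chi$ be a nonprincipal character modulo a prime $q$, and put $M(\chi):=\max_H|\sum_{n\leq H}\chi(n)|$. On $\Z_q^2$, give the frequency $(\xi,s\xi)$ the coefficient $\bar\chi(\xi)$, and order the frequencies by $s$. The $s$th block is a Gauss sum times $\chi(x+sy)$, so $\mathcal D\geq\frac12q^{1/2}M(\chi)$ whenever $y\neq0$. By Lemma \ref{l:finite} and \eqref{e:WV}, a bound $\mathbf V_p(N,\infty)=o(N^{1/p-1/2}\log N)$ for a single $p\in[1,2)$ would imply $M(\chi)=o(q^{1/2}\log q)$.
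\end{remark}

\subsection{The Proof of Corollary \ref{c:weyl}}
Write $\ell(N):=\log N/\log\log N$, and let $N$ be large. By Theorem \ref{t:flat}, there are $\sigma$ and $\lambda\leq N$ such that $E:=\{G_\sigma>\lambda\}$ satisfies $\lambda|E|\gtrsim N^{1/2}\ell(N)$. In particular $J:=\lceil1/|E|\rceil\leq N$. A \emph{stage} of size $N$ consists of $J$ consecutive blocks
\[ \lambda^{-1}\sum_{j\leq N}e(\sigma(j)Mx),\]
each with its own positive integer $M$. A stage has at most $N^2$ terms, and the squares of its coefficients sum to $JN/\lambda^2\lesssim\ell(N)^{-2}$.

Concatenate stages of sizes $N_1<N_2<\cdots$. After each stage, insert with coefficient zero an unused integer of least absolute value. Choose the $N_i$ so that fewer than $N_i^2$ terms precede the $i$th stage and $\sum_iw(2N_i^2)\ell(N_i)^{-2}<\infty$. Then $\sum_j|a_j|^2w(j)<\infty$.

For the $m$th block let $E_m:=\{x:Mx\in E\}$, with the $M$ and $E$ belonging to that block. Take $M$ larger than all earlier frequencies in absolute value. Since dilations of $\T$ are mixing, we can also take it so large that
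\[ |E_m\cap E_{m'}|\leq(1+2^{-m})|E_m||E_{m'}|\qquad\text{for all }m'<m.\]
Every integer then occurs exactly once as a frequency. Each stage contributes at least $1$ to $\sum_m|E_m|$. By the Erd\H os--R\'enyi form of the Borel--Cantelli lemma, almost every $x$ lies in infinitely many $E_m$. For $x\in E_m$, some initial segment of the $m$th block has modulus greater than $1$. So the series diverges almost everywhere. \qed

\end{document}
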